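# The σ_k-Yamabe problem below the middle dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M^n,g)$ be a closed $k$-admissible manifold with $2\le k<n/2$. Suppose that $n\le 2k+7$, or that the Weyl tensor and its first derivative have no common zero. We prove that $[g]$ contains an admissible metric of constant $\sigma_k$-curvature, and that the set of normalized solutions is compact unless $(M,g)$ is conformally the round sphere. Together with known results, this solves the $\sigma_k$-Yamabe problem for every $k$ in dimensions $n\le 13$, and for generic admissible metrics in every dimension. The proof uses no volume hypothesis, no variational structure and no positive mass theorem.

## 1. Introduction

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold, with Weyl tensor $W$ and Schouten tensor
$$A_g=\frac1{n-2}\Big(\mathrm{Ric}-\frac{\mathrm{Scal}}{2(n-1)}g\Big).$$
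Let $\Gamma$ be the cone of symmetric endomorphisms with $\sigma_1,\dots,\sigma_k>0$, and put
$$S(g)=2g^{-1}A_g,\qquad F(S)=\Big(\sigma_k(S)\Big/\binom nk\Big)^{1/k}.$$
The metric $g$ is *$k$-admissible* if $S(g)\in\Gamma$ everywhere. Given such a $g$, the $\sigma_k$-Yamabe problem of Viaclovsky [V] asks for a metric $\hat g\in[g]$ with
$$F(S(\hat g))=1,\qquad S(\hat g)\in\Gamma. \tag{1.1}$$

### Known results

For $k\ge n/2$, Gursky and Viaclovsky [GV1] introduced the maximal volume $\Lambda_k(M,[g])$. They proved existence and compactness for (1.1) when $\Lambda_k<\mathrm{vol}(S^n)$, and so solved the problem in dimension four. The best results now known are the following.

* **$k\ge n/2$.** Solutions exist, and they form a compact set unless $(M,g)$ is conformally round. See Gursky–Viaclovsky [GV2] and Trudinger–Wang [TW1] for $k>n/2$. For $k=n/2$ see Chang–Gursky–Yang [CGY] ($n=4$), Trudinger–Wang [TW2] and Li–Nguyen [LN]. The sharp spherical bound on $\Lambda_k$ for $k>n/2$ was recently proved in [N].
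* **Locally conformally flat manifolds.** Existence is due to Guan–Wang [GW2] and Li–Li [LL1], and compactness to Li–Li [LL1, LL2].
* **$k=2$.** Existence is due to Ge–Wang [GeW] for $n>8$ and to Sheng–Trudinger–Wang [STW] in general. The latter also treat other $k$ when the equation is variational. Deng–Lu–Wei [DLW] showed that compactness can fail for $k=2$ and every $n\ge27$.

This leaves the range $3\le k<n/2$ on manifolds that are not locally conformally flat. There the equation is not variational. To my knowledge, the problem has been open for every such pair $(k,n)$, starting with $(3,7)$.

### New results

**Theorem 1.** *Let $2\le k<n/2$ and let $g$ be $k$-admissible. Assume one of the following:*

*(a) $n\le 2k+7$, and $(M,g)$ is not conformally equivalent to the round sphere;*

*(b) $|W|+|\nabla W|>0$ everywhere on $M$.*

*Then (1.1) has a smooth solution $\hat g=e^{-2u}g$. The set of all solutions $u$ is compact in $C^l(M)$ for every $l$.*

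**Corollary 2.** *(i) If $3\le n\le13$ and $1\le k\le n$, then (1.1) is solvable for every $k$-admissible metric.*

*(ii) If $2\le k<n/2$, then existence and compactness hold for a $C^\infty$-open and dense subset of the $k$-admissible metrics on $M$.*

*Proof.* In (i), the cases $k\le2$ and $k\ge n/2$ are known, and the round sphere is trivial. If $3\le k<n/2$, then $n\le13\le 2k+7$, so (a) applies. In (ii), the equation $W=0$ defines a submanifold of the space of 2-jets of metrics, of codimension $n(n+1)(n+2)(n-3)/12>n$. By Thom transversality, $W$ is nowhere zero for an open dense set of metrics. ∎

Some hypothesis such as (a) or (b) is needed for compactness, by [DLW]. We do not settle existence when $n\ge 2k+8$ and $W$, $\nabla W$ have a common zero.

Theorem 1 follows by degree theory from the next result.

**Theorem 3.** *Let $2\le k<n/2$ and let $g$ be $k$-admissible. Let $w_j^{-2}g$ be smooth admissible metrics with*
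$$F(S(w_j^{-2}g))=(w_j/\min w_j)^{\tau_j},\qquad 0\le\tau_j\le2. \tag{1.2}$$
*Suppose that $\min w_j=w_j(p_j)\to0$ and $p_j\to p$.*

*(i) If $n\ge2k+6$, then $W(p)=0$ and $\nabla W(p)=0$.*

*(ii) If $n\le 2k+7$, then $(M,g)$ is conformally equivalent to the round sphere.*

### Method

The general plan is to prove vanishing of the Weyl tensor and then rigidity of a limit metric. This is Schoen's plan for the Yamabe equation, carried out in [LZ, M, KMS]. Condition (b) appears for that equation in [LZ].

For $k\ge2$, ellipticity degenerates away from a bubble. We avoid this difficulty by averaging over geodesic spheres. By concavity, the average satisfies an ordinary differential inequality whose errors are quadratic in the curvature of the background. This makes the first integral of the radial equation (see [V, CHY]) almost monotone, whatever other bubbles are present.

To prove rigidity, we treat the first Newton tensor of the limit metric like a stationary varifold. We use analogues of the monotonicity formula and of White's maximum principle [W], together with Frankel's second variation argument [F].

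## 2. Preliminaries

For a positive function $w$,
$$S(w^{-2}g)=2w\nabla^2w-|\nabla w|^2I+2w^2A_g, \tag{2.1}$$
with indices raised by $g$. Put $U=w^{-(n-2)/2}$ and $L_g=-\Delta_g+\frac{n-2}{4(n-1)}\mathrm{Scal}_g$. Then
$$L_gU=\tfrac{n-2}4\,(\operatorname{tr}S)\,U^{\frac{n+2}{n-2}}. \tag{2.2}$$

**Algebra.** The cone $\Gamma$ is convex and is preserved by adding nonnegative endomorphisms. On $\Gamma$, the function $F$ is concave, increasing and homogeneous of degree one, and $F(S)\le\frac1n\operatorname{tr}S$. Writing $P^\circ$ for the trace-free part of $P$, we have
$$F(I+P)=1+\frac{\operatorname{tr}P}n-\frac{k-1}{2n(n-1)}|P^\circ|^2+O(|P|^3). \tag{2.3}$$

Write $[a,b]=\mathrm{diag}(a,b,\dots,b)$. Since $k\ge2$, if $[a,b]\in\Gamma$ then
$$b>0,\qquad F([a,b])^k=b^k+\tfrac kn b^{k-1}(a-b)>0. \tag{2.4}$$
Let $S\in\Gamma$ and let $e$ be a unit vector. Averaging $S$ over the orthogonal maps that fix $e$ gives
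$$[a,b]\in\Gamma,\quad F([a,b])\ge F(S),\qquad\text{where } a=S(e,e),\ \ b=\frac{\operatorname{tr}S-a}{n-1}. \tag{2.5}$$

For $S\in\overline\Gamma$, put $T=(\operatorname{tr}S)I-S$. Then
$$|S|\le\operatorname{tr}S,\qquad 0\le T(e,e)\le\frac{\operatorname{tr}T}{n-n/k}. \tag{2.6}$$
The first inequality says that $\sigma_1,\sigma_2\ge0$. The others follow from $T(e,e)=(n-1)b$ and $ka+(n-k)b\ge0$.

**Local estimates** ([C, Theorem 1(a)], extending [GW1]). Put $\mathcal F[u]=F(2g^{-1}A_{e^{-2u}g})$. Suppose $u\in C^4$ is an admissible solution of $\mathcal F[u]=f(x,u)>0$ in a ball. Then $|\nabla u|^2+|\nabla^2u|$ is bounded on the half ball. The bound depends only on the geometry and on upper bounds for $f$ and its derivatives up to order two along $u$.

If $f=ce^{(\tau-2)u}$ with $0\le\tau\le2$, rescaling gives, for small $s$,
$$\sup_{B_{s/2}}\big(|\nabla u|^2+|\nabla^2u|\big)\le C\big(s^{-2}+\sup_{B_s}\mathcal F[u]\big). \tag{2.7}$$
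When $f$ is also bounded below, the Evans–Krylov and Schauder estimates bound the higher derivatives.

**Liouville theorem** ([LL2, Theorem 1.3]). Suppose $w^{-2}dy^2$ is an admissible metric on $\mathbb R^n$ with $F(S)=cw^\tau$, where $c>0$ and $\tau\ge0$. Then $\tau=0$ and $w=c_1+c_2|y-y_0|^2$.

Sections 3–7 prove Theorem 3. We pass to subsequences freely and usually omit the index $j$. Constants are independent of $j$.

## 3. Conformal normal coordinates

By [LP, §5] there are metrics $g_j=\Lambda_j^2g$, with $\Lambda_j(p_j)=1$ and $d\Lambda_j(p_j)=0$, such that $\det g_j=1+O(|x|^{10})$ in $g_j$-normal coordinates $x$ at $p_j$. The construction uses only a finite jet of $g$ at $p_j$, so all bounds are uniform in $j$. Write $g_j=\exp h$ in these coordinates. Then
$$h(x)x=0,\qquad \operatorname{tr}h=O(|x|^{10}),\qquad h=H_2+H_3+O(|x|^4),$$
where $H_d$ is a homogeneous matrix-valued polynomial of degree $d$.

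Let $\langle\cdot\rangle$ denote the Euclidean average over the coordinate sphere of radius $r$. For homogeneous polynomial tensors, $(P,P')$ denotes the average of $P\cdot P'$ over the unit sphere, and $\|P\|^2=(P,P)$. Put $\kappa=\frac{n-2}{n+2}$.

**Lemma 4.** *The metric $g_j$ has the following properties.*

*(a) $|\mathrm{Scal}|\le Cr^2$ and $|\mathrm{Ric}(\partial_r,\partial_r)|\le C(\|H_2\|^2r^2+\|H_3\|^2r^4+r^6)$.*

*(b) There are numbers $K_d$ with $\|H_d\|^2\le K_d\le C\|H_d\|^2$ such that*
$$\langle\mathrm{Scal}\rangle=-K_2r^2-K_3r^4+O(\|H_2\|r^4+\|H_3\|r^5+r^6).$$

*(c) $A_{g_j}=B+O(r^2)$, where $B$ is trace-free and linear in $x$. Moreover $\|B\|\le C\|H_3\|$ and $3(H_3,B)=-2\kappa\|B\|^2$.*

*Proof.* Replacing $h$ by its Taylor polynomial of degree 9 changes the curvature by $O(r^8)$. So we may assume $\operatorname{tr}h=0$.

(a) The geodesic spheres now have mean curvature $(n-1)/r$. The Riccati equation gives $\mathrm{Ric}(\partial_r,\partial_r)=-|II^\circ|^2=O(|\partial h|^2)$, which is the second estimate. In particular, $\mathrm{Ric}(0)$ and the full symmetrization of $\nabla\mathrm{Ric}(0)$ vanish. The contracted Bianchi identity then gives $\nabla\mathrm{Scal}(0)=0$.

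(c) Let $H=H_3$ and $V=\operatorname{div}H$. By the proof of (a) and the formula for the linearized Ricci tensor, $A_{g_j}=B+O(r^2)$ with
$$(n-2)B=-\tfrac12\Delta H+\operatorname{sym}\partial V.$$
Here $B$ is trace-free and divergence-free, and $\partial_lB_{ij}+\partial_iB_{jl}+\partial_jB_{li}=0$.

For a vector field $Y$ that is homogeneous of degree $l$, the divergence theorem gives
$$\langle\operatorname{div}Y\rangle=(n+l-1)\langle x\cdot Y\rangle\quad\text{on } r=1. \tag{3.1}$$
Apply this to $B\cdot\partial_iH-H\cdot\partial_iB$, to $BV$, and to the tangential field $HBx$. We get, respectively,
$$(B,\Delta H)=2(n+2)(B,H),\qquad (B,\partial V)=(n+2)(Bx,V),\qquad (Bx,V)=-\tfrac12(B,H).$$
The last identity uses the cyclic relation for $\partial B$. Hence $(n-2)\|B\|^2=-\frac32(n+2)(B,H)$, as claimed.

(b) We use the standard expansion (see [B]):
$$\mathrm{Scal}=\operatorname{div}(\operatorname{div}h-h\operatorname{div}h)+\tfrac12|\operatorname{div}h|^2-\tfrac14|\partial h|^2+O(|h|^2|\partial^2h|+|h||\partial h|^2).$$
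The field $\operatorname{div}h-h\operatorname{div}h$ is tangent to the spheres, so its divergence has average zero. The cross terms between $H_2$ and $H_3$ are odd. This gives the stated expansion, with
$$K_d=\tfrac14\|\partial H_d\|^2-\tfrac12\|V_d\|^2,\qquad V_d=\operatorname{div}H_d.$$

It remains to bound $K_d$ from below. We have $x\cdot V_d=0$, and (3.1) applied to $H_dV_d$ gives $\|V_d\|^2=-(H_d,\operatorname{sym}\partial V_d)$.

The field $V_2$ is linear and tangential, so $\operatorname{sym}\partial V_2=0$. Hence $V_2=0$ and $K_2\ge\|H_2\|^2$.

The field $V=V_3$ has $\operatorname{div}V=(n-2)\operatorname{tr}B=0$. So the constant vector $\Delta V$ satisfies $x\cdot\Delta V=\Delta(x\cdot V)=0$, and $V$ is harmonic. Applying (3.1) to $V_j\partial_iV_j$ and to $V_j\partial_jV_i$ gives
$$\|\partial V\|^2=2(n+2)\|V\|^2,\qquad (\partial V,\partial V^{\mathsf T})=-(n+2)\|V\|^2.$$
Thus $\|\operatorname{sym}\partial V\|^2=\frac{n+2}2\|V\|^2$, and Cauchy–Schwarz gives $2\|V\|^2\le(n+2)\|H_3\|^2$. The entries of $H_3$ are odd, so the Poincaré inequality on the sphere gives $\|\partial H_3\|^2\ge(9+n-1)\|H_3\|^2$. Therefore $K_3\ge\frac32\|H_3\|^2$. ∎

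## 4. The highest bubble

Put $\lambda=2w_j(p_j)$ and $x=\lambda y$. In Sections 4–6, $r=|y|$, and the background metric is $g_\lambda=\exp h(\lambda y)$. Define
$$w(y)=\lambda^{-1}(\Lambda_jw_j)(\lambda y).$$
Then $w^{-2}g_\lambda$ is the pullback of $w_j^{-2}g$. Writing $S=S(w^{-2}g_\lambda)$, we have
$$F(S)=\big(2w/\Lambda_j(\lambda y)\big)^\tau\ge1,\qquad w(0)=\tfrac12,\qquad\nabla w(0)=0. \tag{4.1}$$

By (1.2), $\mathcal F[\log w_j]\le4\lambda^{-2}$. So (2.7) and the higher estimates give smooth local subconvergence of $w$. By the Liouville theorem,
$$\tau\to0,\qquad w\to w_0:=\tfrac12(1+r^2)\quad\text{in }C^\infty_{\rm loc}(\mathbb R^n).$$

We fix the notation
$$\varepsilon_d=\lambda^d\|H_d\|,\qquad\varepsilon^2=\varepsilon_2^2+\varepsilon_3^2,\qquad m=\min\{n-2k,7\},\qquad\nu=m+\tfrac12,$$
$$Z=\tau+\varepsilon^2+\lambda^\nu,\qquad\gamma=\min\{4,n-\tfrac52\},\qquad\omega=\tau+\lambda^\gamma.$$
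Since $k\ge2$, we have $m\le n-4$ and $\nu<2\gamma$. Consequently
$$\omega^2+\varepsilon\omega+\varepsilon^3=o(Z). \tag{4.2}$$

**Lemma 5.** *For each $R$, $\|w-w_0\|_{C^2(B_R)}\le C_R\,\omega$.*

*Proof.* Let $U=w^{-(n-2)/2}$ and $U_0=w_0^{-(n-2)/2}$, and put
$$\mathcal L=L_{g_\lambda}-\tfrac{n(n+2)}4w_0^{-2}.$$
We have $\mathrm{Scal}_{g_\lambda}=O(\lambda^4r^2)$. For radial $f$, we also have $\Delta_{g_\lambda}f=\Delta f+O(\lambda^8r^7)f'$. Hence there are $R_0$ large and $\delta_0$ small such that
$$\mathcal L\,r^{-1/2}\ge c\,r^{-5/2}\quad\text{for }R_0\le r\le\delta_0/\lambda.$$
In particular, $\mathcal L$ satisfies the maximum principle on this annulus.

Since $\operatorname{tr}S\ge nF(S)\ge n$, equation (2.2) and the convexity of $U^{(n+2)/(n-2)}$ give
$$\mathcal L(U-U_0)\ge-C\lambda^4r^{4-n}\ge-C\lambda^\gamma r^{-5/2}$$
on the annulus. On its outer boundary, $U-U_0\ge-C\lambda^{n-2}\ge-C\lambda^\gamma r^{-1/2}$. Put
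$$D=\omega+\max_{\overline B_{R_0}}|U-U_0|,\qquad v_j=(U-U_0)/D.$$
The maximum principle gives
$$v_j\ge-Cr^{-1/2}\quad\text{for }R_0\le r\le\delta_0/\lambda. \tag{4.3}$$

By (2.1), $S(w_0^{-2}g_\lambda)=I+O(\lambda^2)$, and its trace is $n+O(\lambda^4)$. So by (2.3), $w_0$ solves (4.1) up to an error $O(\omega)$ in $C^1_{\rm loc}$. Subtract the equations for $U$ and $U_0$. This shows that $v_j$ solves a linear elliptic equation whose right side is $O(\omega/D)$ in $C^1_{\rm loc}$. After division by a nonvanishing factor, the operator converges locally smoothly to $\Delta+\frac{n(n+2)}4w_0^{-2}$.

The functions $v_j$ are uniformly bounded below and vanish at $0$. The Harnack inequality and Schauder estimates therefore bound them in $C^{2,1/2}_{\rm loc}$. It remains to show that $D\le C\omega$.

Otherwise, a subsequence of $v_j$ converges to a function $v\not\equiv0$ with
$$\Delta v+\tfrac{n(n+2)}4w_0^{-2}v=0,\qquad v(0)=0,\qquad\nabla v(0)=0.$$
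Expand $v$ in spherical harmonics. The components of degrees 0 and 1 vanish, by the conditions at the origin. So $\langle v\rangle=0$, and (4.3) gives $\langle|v|\rangle\le Cr^{-1/2}$.

A coefficient $v_{(l)}(r)$ of degree $l\ge2$ therefore decays at infinity. By its ODE, it is $O(r^{2-n-l})$ at infinity and $O(r^l)$ at $0$. The function $-U_0'>0$ solves the ODE of degree one. The quotient $v_{(l)}/U_0'$ tends to zero at both ends and solves an ODE with negative zeroth-order coefficient, so it vanishes. Thus $v\equiv0$, a contradiction. ∎

## 5. The averaged equation

Let $\bar w(r)=\langle w\rangle$ and $t=\log r$, and let a dot denote $d/dt$. Define
$$\rho=\frac r{\bar w},\qquad z=\frac{\dot\rho}\rho=1-\frac{r\bar w'}{\bar w},\qquad a=2\bar w\bar w''-\bar w'^2,\qquad b=\frac{2\bar w\bar w'}r-\bar w'^2.$$
Direct computation gives
$$\rho^2b=1-z^2,\qquad\dot b=z(a-b),\qquad\rho^2(a+b)=-2\dot z. \tag{5.1}$$

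Define $\hat a$ and $\hat b$ by
$$\hat a=\bar w\,\langle S_{rr}/w\rangle,\qquad\hat a+(n-1)\hat b=\bar w\,\langle\operatorname{tr}S/w\rangle.$$
By (2.5), concavity and (4.1),
$$[\hat a,\hat b]\in\Gamma,\qquad F([\hat a,\hat b])\ge\bar w\langle1/w\rangle\ge1. \tag{5.2}$$

Radial lines are geodesics. Also, the Gauss lemma and the divergence theorem give $\langle\partial_i(g_\lambda^{il}\partial_lw)\rangle=\bar w''+\frac{n-1}r\bar w'$. So (2.1) yields, with $A=A_{g_\lambda}$,
$$\begin{aligned}\hat a&=a-Q+2\bar w\langle wA_{rr}\rangle,\\ \hat b&=b-Q+\tfrac{2\bar w}{n-1}\big\langle w(\operatorname{tr}A-A_{rr})+\nabla\log\sqrt{\det g_\lambda}\cdot\nabla w\big\rangle,\end{aligned} \tag{5.3}$$
where
$$Q=\bar w\langle|\nabla w|^2/w\rangle-\bar w'^2=\bar w\big\langle w\,|\nabla\log(w/\bar w)|^2\big\rangle\ge0.$$

For a large fixed constant $C_0$, put
$$E=C_0(\varepsilon_2^2r^4+\varepsilon_3^2r^6+\lambda^8r^8),\qquad\beta=b+\frac E{\rho^2},\qquad\mu=\rho^n(\beta^k-1),\qquad\alpha=\frac{n-2k}k.$$

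**Lemma 6.** *At every $r\le\delta_0/\lambda$ where $-2\le z\le0$, we have $\hat a\le a+E/\rho^2$ and $0<\hat b\le\beta$. Moreover,*
$$\dot\mu\le12k\,(\mu+\rho^n)^{1-1/k}\rho^\alpha E. \tag{5.4}$$

*Proof.* Let $\eta=\varepsilon_2^2r^2+\varepsilon_3^2r^4+\lambda^8r^6$, and let $P$ be either $A_{rr}$ or $\operatorname{tr}A$. Lemma 4 gives $|P|\le C\lambda^4r^2$ and $|\langle P\rangle|\le C\eta$.

The $L^1$ Poincaré inequality on the sphere and Cauchy–Schwarz give
$$\langle|w-\bar w|\rangle\le CrQ^{1/2},\qquad\langle|\nabla w|\rangle\le(Q+\bar w'^2)^{1/2}\le Q^{1/2}+3\bar w/r.$$
Write $\langle wP\rangle=\bar w\langle P\rangle+\langle(w-\bar w)P\rangle$, and use $|\nabla\log\det g_\lambda|\le C\lambda^8r^7$. Then the last term in each line of (5.3) is at most
$$C\bar w^2\eta+C\bar w\lambda^4r^3Q^{1/2}\le Q+C_0\bar w^2\eta=Q+E/\rho^2.$$
This proves the upper bounds on $\hat a$ and $\hat b$. The bound $\hat b>0$ follows from (2.4).

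By (5.2) and monotonicity, $F([a+E/\rho^2,\beta])\ge1$. By (2.4), this says $a-b\ge\frac nk(\beta^{1-k}-\beta)$. Since $z\le0$ and $\frac d{dt}(E/\rho^2)\le12E/\rho^2$, (5.1) gives
$$\dot\beta\le\tfrac nkz(\beta^{1-k}-\beta)+12E/\rho^2.$$
Substitute this into $\dot\mu=nz\rho^n(\beta^k-1)+k\rho^n\beta^{k-1}\dot\beta$. The terms containing $z$ cancel, and what remains is (5.4). ∎

The next lemma gives the sign of $\mu$ at the edge of the bubble.

**Lemma 7.** *There is $c>0$ such that, for every sufficiently large fixed $R$, at $r=R$ we have*
$$b-1=O(Z),\qquad\rho^n(b-1)\le-c(\tau+\varepsilon^2)+o(Z)\qquad(j\to\infty).$$

*Proof.* In this proof, error terms are uniform on $B_R$ and may depend on $R$.

The Hessian of $w_0$ in the metric $g_\lambda$ is $g_\lambda+\frac12r\partial_rg_\lambda$. So (2.1) and Lemmas 4 and 5 give
$$S=I+S_1+O(\omega),\qquad S_1=w_0(2\lambda^2H_2+3\lambda^3H_3)+2w_0^2\lambda^3B.$$
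The tensor $S_1$ is trace-free and of size $O(\varepsilon)$. By (2.3), (4.1) and (4.2),
$$\operatorname{tr}S-n=n\tau\log(1+r^2)+\frac{k-1}{2(n-1)}|S_1|^2+o(Z).$$
Lemma 5 also gives
$$Q=O(\omega^2),\qquad\bar w\langle1/w\rangle=1+O(\omega^2),\qquad\bar w\langle w\,\mathrm{Scal}\rangle=w_0^2\langle\mathrm{Scal}\rangle+O(\omega^2).$$

Put
$$\rho_0=\frac{2r}{1+r^2},\qquad X=r\rho_0\in(0,2),\qquad z_0=1-X,$$
so that $\rho\to\rho_0$ and $z\to z_0$. From (5.3) and Lemma 4(b) we obtain $a+(n-1)b-n=\Psi+o(Z)$, where
$$\Psi=n\tau\log(1+r^2)+\frac{K_2\lambda^4r^4+K_3\lambda^6r^6}{(n-1)\rho_0^2}+\frac{k-1}{2(n-1)}\langle|S_1|^2\rangle.$$
By parity and Lemma 4(c),
$$\begin{aligned}\rho_0^4\langle|S_1|^2\rangle&=4\varepsilon_2^2r^4X^2+\lambda^6r^6\|3XH_3+2B\|^2\\&=4\varepsilon_2^2r^4X^2+\lambda^6r^6\big(X^2\|3H_3+2\kappa B\|^2+4(1-\kappa X)^2\|B\|^2\big).\end{aligned}$$

By (5.1), $\frac d{dt}\big(\rho^n(b-1)\big)=z\rho^n(a+(n-1)b-n)$. Therefore
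$$\rho^n(b-1)\big|_{r=R}=I_R(\Psi)+o(Z),\qquad I_R(f):=\int_0^Rz_0\rho_0^nf\,\frac{dr}r.$$
This proves $b-1=O(Z)$.

The function $\Psi$ is a combination, with nonnegative coefficients, of
$$\log(1+r^2),\qquad\rho_0^{-2}r^l\ \ (l=4,6,8),\qquad f_*=\rho_0^{-4}r^6(1-\kappa X)^2.$$
Under $r\mapsto1/r$, the function $\rho_0$ is invariant and $z_0$ changes sign. Also $z_0<0$ for $r>1$. Each listed function $f$ other than $f_*$ satisfies $f(r)>f(1/r)$ for $r>1$. For these functions, $I_R(f)$ therefore has a limit in $[-\infty,0)$ as $R\to\infty$.

If $n\le9$, then $\nu<6$, so the coefficient of $f_*$ is $O(\lambda^6)=o(Z)$. If $n\ge10$, we change variables:
$$\lim_{R\to\infty}I_R(f_*)=\int_0^2(1-X)(1-\kappa X)^2X^{n/2}(2-X)^{n/2-6}\,dX.$$
For $n=10$ this is $-\infty$. For $n\ge11$, the moments $M_i=\int_0^2X^{i+n/2}(2-X)^{n/2-6}dX$ satisfy $M_{i+1}/M_i=\frac{n+2+2i}{n-4+i}$. So the integral equals
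$$\frac{M_0}{n-4}\Big(-6+\frac{14(n-2)}{n-3}-\frac{8(n-2)(n+4)}{(n+2)(n-3)}\Big)=\frac{(44-10n)M_0}{(n-4)(n-3)(n+2)}<0.$$
Since $K_d\lambda^{2d}\ge\varepsilon_d^2$, the lemma follows. ∎

## 6. The neck

**Proposition 8.** *For large $j$, we have $\tau+\varepsilon^2<\lambda^\nu$.*

*If $n\le2k+7$, there are also $R,\delta>0$ such that $1\le r\rho\le3$ on $[R,\delta/\lambda]$. Moreover, for each fixed $s\le\delta/2$,*
$$\limsup_{j\to\infty}\int_{s/\lambda}^{2s/\lambda}\rho^2\,\bar w\,\langle\operatorname{tr}S/w\rangle\,\frac{dr}r\le Cs^4. \tag{6.1}$$

*Proof.* We treat two cases together:

* **(A)** $\tau+\varepsilon^2\ge\lambda^\nu$ along a subsequence;
* **(B)** $n\le2k+7$.

We must show that (A) is impossible and that (B) gives the stated estimates. The constants $C$, $C_1$, $c$ below do not depend on $R$ or $\delta$.

For $1\le r\le1/\lambda$,
$$E\le C(\lambda r)^4,\qquad E\le C\big(\varepsilon^2r^m+(\lambda r)^{m+1}\big).$$
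Since $m\le n-4$, the second bound gives
$$R^{2-n}E(R)+\int_R^{1/\lambda}r^{1-n}E\,dr\le CR^{-2}\varepsilon^2+C\lambda^{m+1}. \tag{6.2}$$

Take $R$ large and $\delta\le\delta_0$ small. Let $J=[R,r_*]$ be the largest such subinterval of $[R,\delta/\lambda]$ on which
$$|1+z|\le\tfrac12,\qquad1\le r\rho\le3. \tag{6.3}$$
For large $j$, the pair $(1+z,r\rho)$ at $r=R$ is within $CR^{-2}$ of $(0,2)$. So $J$ is nontrivial.

On $J$, Lemma 6 gives
$$\dot\mu\le C_1\mu_+^{1-1/k}r^{-\alpha}E+C_1r^{2-n}E.$$
Put $\mu^*(r)=\mu(r)+C_1\int_r^{1/\lambda}s^{1-n}E(s)\,ds$. Then $\mu\le\mu^*$ and
$$\dot\mu^*\le C_1(\mu_+^*)^{1-1/k}r^{-\alpha}E\quad\text{on }J. \tag{6.4}$$
At $r=R$ we have $\mu=k\rho^n(b-1)+k\rho^{n-2}E+o(Z)$. For $R$ large, Lemma 7 and (6.2) therefore give
$$\mu^*(R)\le-c(\tau+\varepsilon^2)+o(\lambda^\nu).$$

In case (A), $\mu^*(R)\le-c\lambda^\nu$. By (6.4), $\mu^*$ is nonincreasing while it is negative. Hence
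$$\mu\le-c\lambda^\nu\quad\text{on }J. \tag{6.5}$$
In case (B), $\alpha=m/k<4$. Integrating (6.4) gives $\mu_+^{1/k}\le\lambda^{\nu/k}+C\lambda^4r^{4-\alpha}$. In both cases, therefore,
$$r^\alpha\mu_+^{1/k}\le\lambda^{1/(2k)}(\lambda r)^\alpha+C(\lambda r)^4\quad\text{on }J.$$

Since $\beta>0$, (5.1) gives
$$-E<1-z^2\le\rho^2\beta=\rho^{-\alpha}(\mu+\rho^n)^{1/k}\le\rho^2+\rho^{-\alpha}\mu_+^{1/k}.$$
Hence, on $J$,
$$|1+z|\le|1-z^2|\le C\big(r^{-2}+(\lambda r)^4+\lambda^{1/(2k)}(\lambda r)^\alpha\big). \tag{6.6}$$
The right side and its integral in $t$ over $J$ are both at most $C(R^{-2}+\delta^4+\lambda^{1/(2k)})$. Also $\frac d{dt}\log(r\rho)=1+z$. So for $R$ large, $\delta$ small and $j$ large, the inequalities (6.3) are strict on $J$. It follows that $r_*=\delta/\lambda$.

At $r=\delta/\lambda$ we now have $\mu>-\rho^n\ge-(3\lambda/\delta)^n$. Since $\nu<n$, this contradicts (6.5). So (A) is impossible.

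In case (B), Lemma 6 and (5.1) give
$$\rho^2\bar w\langle\operatorname{tr}S/w\rangle\le\rho^2(a+(n-1)b)+nE=-2\dot z+(n-2)(1-z^2)+nE.$$
Integrating this and using (6.6) proves (6.1). ∎

**Proof of Theorem 3(i).** If $n\ge2k+6$, then $\nu>6$. Proposition 8 gives $\|H_2\|+\|H_3\|\to0$. So the curvature tensor of $g_j$ and its first covariant derivative tend to zero at $p_j$. The Weyl tensor is conformally invariant and $\Lambda_j=1+O(|x|^2)$. Hence $W(p)=0$ and $\nabla W(p)=0$. ∎

## 7. The limit metric: proof of Theorem 3(ii)

Assume $n\le2k+7$. We may assume that the functions $\Lambda_j$ and the charts $x$ converge smoothly. From now on $r=|x|$ in the limit chart at $p$. Put
$$\varphi_j=\lambda w_j,\qquad U_j=\varphi_j^{-(n-2)/2},\qquad\mathfrak m_j=(L_gU_j)\,dv_g.$$
We have $S(\varphi_j^{-2}g)=\lambda^2S(w_j^{-2}g)$, so (2.2) gives
$$\mathfrak m_j\ge c\,\lambda^{-\frac{n-2}2}w_j^{-\frac{n+2}2}\,dv_g. \tag{7.1}$$
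Since $\mathrm{Scal}_g>0$, the Green's function $G$ of $L_g$ is positive and comparable to $d_g^{2-n}$. We have $U_j=\int G(\cdot,q)\,d\mathfrak m_j(q)$.

### Step 1. Convergence away from a finite set

The bound on $\rho$ in Proposition 8, at $|x|=\delta$, gives $\max\varphi_j\ge c$. So $\min U_j\le C$, and therefore $\mathfrak m_j(M)\le C$. Pass to a weak limit $\mathfrak m$.

On $B_\lambda(p_j)$ we have $w_j\le C\lambda$, so (7.1) gives $\mathfrak m_j(M)\ge c$. Thus $U_j\ge c$, which means $w_j\le C/\lambda$. As $\tau<\lambda^\nu$, the right side of (1.2) tends uniformly to $1$. So (2.7) becomes
$$\sup_{B_{s/2}}\big(|\nabla\log w_j|^2+|\nabla^2\log w_j|\big)\le C\big(s^{-2}+\sup_{B_s}w_j^{-2}\big). \tag{7.2}$$

Suppose $\inf_{B_{s/2}(q)}w_j\to0$ along a subsequence. Let $q_j$ maximize $(s-d_g(q,\cdot))/w_j$ on $B_s(q)$, and put $l_j=w_j(q_j)\ge\lambda/2$. For large $j$, the ball $B_{2l_j}(q_j)$ lies in $B_s(q)$, and $w_j\ge l_j/2$ on it. By (7.2), $w_j\le Cl_j$ on $B_{l_j}(q_j)$. Then (7.1) gives
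$$\mathfrak m_j(B_s(q))\ge c(l_j/\lambda)^{(n-2)/2}\ge c_1,$$
where $c_1>0$ is independent of $q$ and $s$.

Let $\Sigma=\{q:\mathfrak m(\{q\})\ge c_1\}$. This set is finite and contains $p$. On the connected manifold $N=M\setminus\Sigma$, the functions $w_j$ are locally bounded away from zero.

By (7.2) and the bounds $U_j\ge c$ and $\|U_j\|_{L^1}\le C$, the functions $\log\varphi_j$ are bounded in $C^2_{\rm loc}(N)$. So $\varphi_j\to\varphi>0$ in $C^1_{\rm loc}(N)$ and weakly-$*$ in $W^{2,\infty}_{\rm loc}(N)$. The limit satisfies
$$U_\infty:=\varphi^{-(n-2)/2}=\int G(\cdot,q)\,d\mathfrak m(q).$$
Near each $q\in\Sigma$, this gives $\varphi\le Cd_g(q,\cdot)^2$. Hence $g_\infty=\varphi^{-2}g$ is a complete $C^{1,1}_{\rm loc}$ metric on $N$.

Since $w_j\to\infty$ locally uniformly on $N$, (7.2) gives $|\nabla\log\varphi|^2+|\nabla^2\log\varphi|\le Cr^{-2}$ near $p$. As $s\to0$, the functions $s^{n-2}U_\infty(sx)$ converge in $L^1_{\rm loc}$ to a positive multiple of $|x|^{2-n}$. Indeed, by dominated convergence only the atom of $\mathfrak m$ at $p$ contributes to the limit. The derivative bounds upgrade this to $C^1$ convergence on annuli. Thus, for some $c_*>0$,
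$$\varphi=c_*r^2(1+o(1)),\qquad r\partial_r\log\varphi=2+o(1)\qquad(r\to0). \tag{7.3}$$

Let $S=S(g_\infty)\in L^\infty_{\rm loc}$ and $T=(\operatorname{tr}S)I-S$. By (2.1), $S$ is the weak-$*$ limit of $S(\varphi_j^{-2}g)$. So $S\in\overline\Gamma$ almost everywhere, by convexity.

From now on, derivatives and volumes refer to $g_\infty$. The contracted Bianchi identity passes to the limit, because the Christoffel symbols converge locally uniformly. It gives
$$\int_NT\cdot\nabla Y\,dv=0 \tag{7.4}$$
for every compactly supported $C^1$ vector field $Y$.

Finally, consider the annulus $s\le|x|\le2s$ in (6.1). For $s$ small and $j$ large, we have $\rho^2\ge c\lambda^2s^{-2}$ there, and $\bar w/w\ge c$ by (7.3). So the mean of $\operatorname{tr}S(g_\infty)$ over this annulus is $O(s^6)$. Its $g_\infty$-volume is $O(s^{-n})$. Therefore
$$\int_{\{s\le r\le2s\}}\operatorname{tr}T\,dv\le Cs^{6-n}. \tag{7.5}$$

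### Step 2. The tensor $T$ vanishes near $p$

Let $Y_0=-r\partial_r$ and $e=Y_0/|Y_0|$. By the Gauss lemma, $e$ is normal to the level sets of $r$. By (7.3),
$$\operatorname{sym}\nabla Y_0=I+o(1)\qquad(r\to0). \tag{7.6}$$
So for a function $f(r)$,
$$T\cdot\nabla(fY_0)=(1+o(1))f\operatorname{tr}T-rf'\,T(e,e).$$

Since $n/k\le2+7/k<6$, we can choose $\theta$ with
$$\max\{0,n-6\}<\theta<n-n/k.$$
Let $\chi$ be smooth and nonincreasing, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. For $s\ll r_0$, put
$$f=r^\theta\chi(r/r_0)\big(1-\chi(r/s)\big).$$
Then $-rf'\ge-\theta f-Cs^\theta\mathbf 1_{\{s\le r\le2s\}}$. If $r_0$ is small, (7.4), (2.6) and (7.5) give
$$c\int f\operatorname{tr}T\,dv\le Cs^{\theta+6-n}.$$
Letting $s\to0$ shows that $T=0$ on $\{0<r<r_0\}$.

### Step 3. The tensor $T$ vanishes everywhere

Let $\mathcal K\subset N$ be the essential support of $T$. On $N\setminus\mathcal K$ we have $S=0$, so $L_gU_\infty=0$. Thus $g_\infty$ is smooth and Ricci-flat there. Suppose $\mathcal K\ne\emptyset$.

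**Claim.** *There are a point $q\in\mathcal K$ and a smooth function $\psi$ near $q$ with these properties: $\psi(q)=0$, $d\psi(q)\ne0$, $\psi\ge0$ on $\mathcal K$, and the trace of $\nabla^2\psi(q)$ over $\ker d\psi(q)$ is negative.*

By (7.6), for small $r_1<r_0$ the hypersurface $\Pi=\{r=r_1\}$ is strictly convex, with $Y_0$ pointing outward. The set $\mathcal K$ lies on its inner side.

Mollify $\varphi$, using a partition of unity, to obtain smooth conformal metrics $g^{(i)}$. We can arrange that:

* the ratio $g^{(i)}/g_\infty$ tends to 1 uniformly;
* $g^{(i)}\to g_\infty$ in $C^1_{\rm loc}(N)$ and in $C^2_{\rm loc}(N\setminus\mathcal K)$;
* the metrics $g^{(i)}$ are bounded in $C^2_{\rm loc}(N)$.

Let $\zeta_i:[0,\ell_i]\to N$ be a shortest unit-speed $g^{(i)}$-geodesic from $\Pi$ to $\mathcal K$, ending at $q_i$. These curves lie in a fixed compact set, on which the curvatures are uniformly bounded. The point $\zeta_i(t)$ has distance $\ell_i-t$ from $\mathcal K$. Consequently
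$$\int_0^{\ell_i}\mathrm{Ric}_{g^{(i)}}(\zeta_i',\zeta_i')\,dt\to0.$$

Work for the moment in the metric $g^{(i)}$. For small $v=v^\perp+v_0\zeta_i'(\ell_i)$ in $T_{q_i}N$, let $V(t)$ be the parallel transport of $v^\perp$ along $\zeta_i$. Choose a family of curves from $\Pi$ to $\exp_{q_i}v$, smooth in $v$, with variation field $V+(t/\ell_i)v_0\zeta_i'$. Define $\psi_i(\exp_{q_i}v)$ to be the length of the corresponding curve minus $\ell_i$.

Then $\psi_i\ge0$ on $\mathcal K$, $\psi_i(q_i)=0$, and the gradient of $\psi_i$ at $q_i$ is $\zeta_i'(\ell_i)$. By the second variation formula, the trace of its Hessian over $\ker d\psi_i(q_i)$ equals
$$-H_\Pi-\int_0^{\ell_i}\mathrm{Ric}_{g^{(i)}}(\zeta_i',\zeta_i')\,dt.$$
Here $H_\Pi\ge c>0$ is the mean curvature of $\Pi$ at $\zeta_i(0)$. The Hessians of $\psi_i$ at $q_i$ for $g^{(i)}$ and for $g_\infty$ differ by $o(1)$. Taking $i$ large proves the Claim.

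Add a small multiple of $d_g(q,\cdot)^2$ to $\psi$. On a small closed ball $O$ about $q$, we then have
$$\psi>0\ \text{ on }(\mathcal K\cap O)\setminus\{q\},\qquad|\nabla\psi|\ge c,\qquad\Delta\psi-\nabla^2\psi(e,e)\le-c,$$
where now $e=\nabla\psi/|\nabla\psi|$.

At a point where $\operatorname{tr}S>0$, put $\xi=T(e,e)/\operatorname{tr}S\ge0$. By (2.6),
$$\Big|\frac T{\operatorname{tr}S}-(I-e\otimes e)\Big|^2=\Big|\frac S{\operatorname{tr}S}-e\otimes e\Big|^2\le2\xi.$$
Hence $-T\cdot\nabla^2\psi\ge(c-C\sqrt\xi)\operatorname{tr}S$ on $O$.

Let $\chi_0$ be a cutoff function supported in $O$ and equal to 1 near $q$. For small $\eta>0$, it equals 1 near $\mathcal K\cap O\cap\{\psi\le\eta\}$. Take
$$Y=-\chi_0(\eta-\psi)_+^3\nabla\psi.$$
On $\mathcal K\cap O$ we have $\eta-\psi\le\eta$. So, almost everywhere on $O$,
$$T\cdot\nabla Y\ge(\eta-\psi)_+^3\Big(c-C\sqrt\xi+\frac{3c^2\xi}\eta\Big)\operatorname{tr}S\ge\frac c2(\eta-\psi)_+^3\operatorname{tr}S,$$
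provided $\eta$ is small enough. By (7.4), $T$ vanishes near $q$. This contradicts $q\in\mathcal K$, so $\mathcal K=\emptyset$.

### Step 4. Conclusion

The manifold $(N,g_\infty)$ is smooth, complete and Ricci-flat. By (7.3), in the coordinates $x/|x|^2$ its end at $p$ is asymptotic in $C^0$ to a Euclidean metric. So its asymptotic volume ratio is at least one. By the equality case of the Bishop–Gromov theorem, $(N,g_\infty)$ is isometric to $\mathbb R^n$.

By continuity, $W\equiv0$ on $M$. Also $\pi_1(M)=\pi_1(N)$ is trivial. Kuiper's theorem [K] says that a closed, simply connected, locally conformally flat manifold is conformally equivalent to the round sphere. This proves Theorem 3. ∎

## 8. Proof of Theorem 1

Under either (a) or (b), Theorem 3 shows that all admissible solutions of (1.2) with $\tau\in[0,2]$ satisfy
$$\min w\ge c>0. \tag{8.1}$$
Under (b), one uses part (i) if $n\ge2k+6$ and part (ii) otherwise.

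Let $\bar u$ be the mean of $u$ over $M$, and let $f_0=\mathcal F[0]>0$. As in [GV1], we use a homotopy with a nonlocal term:
$$\mathcal F[u]=e^{\Phi_\tau(u)},\qquad\Phi_\tau(u)=\begin{cases}-2u+\tau(u-\bar u),&0\le\tau\le2,\\-2\bar u+(\tau-2)\log f_0,&2\le\tau\le3.\end{cases} \tag{8.2}$$
At $\tau=0$ this is (1.1). Every admissible $u$ satisfies
$$\mathcal F[u]\le f_0\ \text{ at a maximum point of }u,\qquad\mathcal F[u]\ge f_0\ \text{ at a minimum point of }u. \tag{8.3}$$

**A priori bounds.** Let $u$ be an admissible solution of (8.2).

If $\tau\le2$, a constant multiple $w$ of $e^u$ solves (1.2). By (8.1),
$$\mathcal F[u]=w^{-2}(w/\min w)^\tau\le(\min w)^{-2}\le C.$$
So (2.7) bounds $\nabla u$ and $\nabla^2u$. Then $\Phi_\tau(u)=-2\bar u+O(1)$, and (8.3) bounds $\bar u$.

If $\tau\ge2$, then (8.3) bounds $\bar u$ directly, and the local estimates bound $\nabla u$ and $\nabla^2u$.

In both cases $u$ is bounded in $C^2$ and $\mathcal F[u]$ is bounded below. Hence $u$ is bounded in every $C^l$, uniformly in $\tau$. Taking $\tau=0$ proves compactness.

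**Existence.** For $f\in C^{2,1/2}(M)$, the equation $\mathcal F[v]=e^{v+f}$ has a unique admissible solution $v=\mathcal T(f)\in C^{4,1/2}(M)$. To see this, note that the maximum principle gives uniqueness, a $C^0$ bound and invertibility of the linearization. The estimates of Section 2 give the higher bounds. The continuity method then applies, starting from $f=\log f_0$ and $v=0$.

The map $\mathcal T$ is compact and $C^1$ on $C^{2,1/2}(M)$. The admissible solutions of (8.2) are exactly the zeros of
$$u\mapsto u-\mathcal T(\Phi_\tau(u)-u).$$
By the a priori bounds, the Leray–Schauder degree of this map on a large ball is independent of $\tau$.

At $\tau=3$ the equation is $\mathcal F[u]=f_0e^{-2\bar u}$, and (8.3) forces $\bar u=0$. Then $\mathcal F[u]-\mathcal F[0]=0$ can be written as a linear elliptic equation for $u$ with no zeroth-order term. By the strong maximum principle $u$ is constant, so $u=0$.

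The linearized equation at this solution is $a^{il}\nabla_i\nabla_lv+2f_0\bar v=0$, with $(a^{il})$ positive definite. Evaluating at the extrema of $v$ gives $\bar v=0$. The strong maximum principle then gives $v=0$.

So the only zero at $\tau=3$ is nondegenerate, and the degree is $\pm1$. Hence (8.2) has an admissible solution at $\tau=0$, and it is smooth by elliptic regularity. ∎

## References

[B] S. Brendle, Blow-up phenomena for the Yamabe equation, *J. Amer. Math. Soc.* 21 (2008).

[C] S.-Y. S. Chen, Local estimates for some fully nonlinear elliptic equations, *Int. Math. Res. Not.* (2005); arXiv:math/0510652.

[CGY] S.-Y. A. Chang, M. Gursky, P. Yang, An a priori estimate for a fully nonlinear equation on four-manifolds, *J. Anal. Math.* 87 (2002).

[CHY] S.-Y. A. Chang, Z.-C. Han, P. Yang, Classification of singular radial solutions to the $\sigma_k$ Yamabe equation on annular domains, *J. Differential Equations* 216 (2005).

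[DLW] B. Deng, H. Lu, J. Wei, Blow-up phenomena for the $\sigma_2$-Yamabe equation, arXiv:2607.11067.

[F] T. Frankel, On the fundamental group of a compact minimal submanifold, *Ann. of Math.* 83 (1966).

[GeW] Y. Ge, G. Wang, On a fully nonlinear Yamabe problem, *Ann. Sci. École Norm. Sup.* 39 (2006).

[GV1] M. Gursky, J. Viaclovsky, Volume comparison and the $\sigma_k$-Yamabe problem, *Adv. Math.* 187 (2004); arXiv:math/0210302.

[GV2] M. Gursky, J. Viaclovsky, Prescribing symmetric functions of the eigenvalues of the Ricci tensor, *Ann. of Math.* 166 (2007).

[GW1] P. Guan, G. Wang, Local estimates for a class of fully nonlinear equations arising from conformal geometry, *Int. Math. Res. Not.* (2003).

[GW2] P. Guan, G. Wang, A fully nonlinear conformal flow on locally conformally flat manifolds, *J. Reine Angew. Math.* 557 (2003).

[K] N. Kuiper, On conformally-flat spaces in the large, *Ann. of Math.* 50 (1949).

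[KMS] M. Khuri, F. Marques, R. Schoen, A compactness theorem for the Yamabe problem, *J. Differential Geom.* 81 (2009).

[LL1] A. Li, Y. Y. Li, On some conformally invariant fully nonlinear equations, *Comm. Pure Appl. Math.* 56 (2003).

[LL2] A. Li, Y. Y. Li, On some conformally invariant fully nonlinear equations, II. Liouville, Harnack and Yamabe, *Acta Math.* 195 (2005); arXiv:math/0403442.

[LN] Y. Y. Li, L. Nguyen, A compactness theorem for a fully nonlinear Yamabe problem under a lower Ricci curvature bound, *J. Funct. Anal.* 266 (2014).

[LP] J. Lee, T. Parker, The Yamabe problem, *Bull. Amer. Math. Soc.* 17 (1987).

[LZ] Y. Y. Li, L. Zhang, Compactness of solutions to the Yamabe problem. II, *Calc. Var. PDE* 24 (2005).

[M] F. Marques, A priori estimates for the Yamabe problem in the non-locally conformally flat case, *J. Differential Geom.* 71 (2005).

[N] *A note on $\sigma_k$ maximal conformal volume*, arXiv:2610.33986.

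[STW] W. Sheng, N. Trudinger, X.-J. Wang, The Yamabe problem for higher order curvatures, *J. Differential Geom.* 77 (2007).

[TW1] N. Trudinger, X.-J. Wang, On Harnack inequalities and singularities of admissible metrics in the Yamabe problem, *Calc. Var. PDE* 35 (2009).

[TW2] N. Trudinger, X.-J. Wang, The intermediate case of the Yamabe problem for higher order curvatures, *Int. Math. Res. Not.* (2010).

[V] J. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations, *Duke Math. J.* 101 (2000).

[W] B. White, The maximum principle for minimal varieties of arbitrary codimension, *Comm. Anal. Geom.* 18 (2010).
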